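\documentclass[11pt,oneside]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\SL{\mathrm{SL}}
\newcommand\SU{\mathrm{SU}}
\newcommand\dd{\mathrm{d}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cJ{\mathcal{J}}
\newcommand\OO{\mathrm{O}}
\newcommand\oo{\mathrm{o}}
\newcommand\sump{\sideset{}{^P}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

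\title[Weyl sums over prime geodesics]{Weyl sums over prime geodesics\\ on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact hyperbolic 3-manifold is non-arithmetic if and only if every non-constant real polynomial in the traces of its prime geodesics is equidistributed modulo one. Equidistribution then holds jointly with length and holonomy, with a power saving. On every such manifold, arithmetic or not, we determine the exact exponent of the frequency at which cancellation in the corresponding Weyl sums first fails.
\end{abstract}

\subjclass[2020]{Primary 11F72; Secondary 11J71, 11L15, 22E40, 53C22}
\keywords{Prime geodesic theorem, holonomy, hyperbolic 3-manifold, Weyl sums, arithmeticity}

\maketitle

\section{Introduction}

At coarse resolution, the closed geodesics of all compact hyperbolic manifolds of a given dimension are distributed alike. At fine resolution, arithmetic manifolds stand apart: their traces lie on finitely many lattices or quasicrystals, which forces gaps and large multiplicities in the length spectrum and affects the statistics of the Laplace eigenvalues \cite{LuoSarnak}. One expects a non-arithmetic manifold to show no such pattern, even approximately and even among a small share of its geodesics. The usual estimates from the trace formula stop short of the scale at which this could be tested. In this paper we estimate sums over prime geodesics at that scale and far below it.

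\subsection{Prime geodesic theorems and distribution modulo one}

Let $M=\Gamma\backslash\mathbb{H}^3$ be a compact oriented hyperbolic 3-manifold. Its fundamental group lifts to $G=\SL_2\CC$ \cite{Culler}, and \emph{throughout the paper $\Gamma$ denotes a torsion-free uniform lattice in $G$}. A non-identity conjugacy class $[\gamma]$ has a complex length $\CC\ell(\gamma)=\ell(\gamma)+i\hol(\gamma)$, with $\tr\gamma=\pm2\cosh(\CC\ell(\gamma)/2)$. For intervals $I\subseteq[0,x]$ and $J\subseteq\R/2\pi\Z$, let $\pi_\Gamma(I,J)$ be the number of primitive classes with length in $I$ and holonomy in $J$.

Refining the theorems of Sarnak \cite{Sarnak} and Sarnak--Wakayama \cite{SW} (see also \cite{MMO}), Dever and Mili\'cevi\'c \cite[Theorem 1.1]{DM} proved the ambient prime geodesic theorem
\begin{equation}\label{ambient}
\pi_\Gamma(I,J)=\frac{|J|}{2\pi}\int_{I\cap[2,\infty)}\dd\varpi_\Gamma(t)+\OO_\Gamma\big(e^{5x/3}\big),
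\end{equation}
where $\varpi_\Gamma$ has an explicit density asymptotic to $e^{2t}/t$. They also obtain asymptotics in boxes of side $e^{-(1/4-\epsilon)x}$, and cancellation in sums of $e^{in\hol(\gamma)}$ for $0<|n|\leqslant e^{(1/2-\epsilon)x}$. Stronger error terms in the length aspect are known for Bianchi groups \cite{BCCFL,Kaneko,LiQi}, by methods that depend on their arithmetic.

Knowing a complex length to within $e^{-\ell/2}$ amounts to knowing the trace to within a bounded error. This is the scale at which arithmeticity becomes visible. Our main result shows that nothing comparable happens on any other manifold.

\begin{theorem}\label{main}
Suppose that $\Gamma$ is not arithmetic, and let $P:\CC\simeq\R^2\to\R$ be a non-constant polynomial. There is $\delta>0$, depending only on $\Gamma$ and $\deg P$, such that for all intervals $I\subseteq[0,x]$, $J\subseteq\R/2\pi\Z$ and $L\subseteq\R/\Z$,
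\begin{multline}\label{main-eq}
\big|\big\{[\gamma]\textnormal{ primitive}:\ell(\gamma)\in I,\ \hol(\gamma)\in J,\ P(\tr\gamma)\in L\bmod 1\big\}\big|\\
=|L|\,\pi_\Gamma(I,J)+\OO_{\Gamma,P}\big(e^{(2-\delta)x}\big).
\end{multline}
The same holds with $\alpha e^{\ell(\gamma)}$ in place of $P(\tr\gamma)$, for every real $\alpha\neq0$.

Conversely, if $\Gamma$ is arithmetic, there is a non-zero linear $P$ for which the values $P(\tr\gamma)$, ordered by length, are not equidistributed modulo one.
\end{theorem}

The norm $e^{\ell(\gamma)}$ plays the part of a prime number, so this is an analogue of Vinogradov's theorem on polynomials at primes. No irrationality is asked of the coefficients: non-arithmeticity takes its place. For $P$ of degree $m$, the last condition in \eqref{main-eq} cuts the length--holonomy cylinder into strips of width about $e^{-mx/2}$.

The complex length spectrum detects arithmeticity and determines the commensurability class of an arithmetic manifold \cite{Reid,CHLR}. By Theorem~\ref{main}, approximate knowledge of a small part of the spectrum is already enough to detect arithmeticity.

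\begin{corr}\label{stability}
Let $\Gamma'<G$ be an arithmetic lattice. Suppose that, along a set of primitive classes of $\Gamma$ of positive upper density, the distance from $\CC\ell(\gamma)$ to the complex length spectrum of $\Gamma'$ is $\oo(e^{-\ell(\gamma)/2})$. Then $\Gamma$ is arithmetic.
\end{corr}

The precision is optimal. Every Gaussian integer is a trace of $\Gamma'=\SL_2\Z[i]$, so with $\OO$ in place of $\oo$ the hypothesis would hold for every $\Gamma$.

\subsection{Heights, arithmeticity, and the range of cancellation}\label{range-sec}

We deduce Theorem~\ref{main} from an estimate that applies to all $\Gamma$ and has a sharp range. By a \emph{type} we mean a pair of integers $j=(a,b)$ with $a\geqslant b\geqslant0$ and $m_j:=a+b\geqslant1$. Let $\chi_j$ be the character of $\rho_j=\mathrm{Sym}^a\otimes\overline{\mathrm{Sym}^b}$. It takes values in $\F_j$, where $\F_j=\R$ if $a=b$ and $\F_j=\CC$ otherwise. For example,
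\begin{equation}\label{examples}
\chi_{(1,0)}=\tr,\qquad \chi_{(2,0)}=1+2\cosh\CC\ell,\qquad \chi_{(1,1)}=2\cosh\ell+2\cos\hol.
\end{equation}
Let $K_j\subseteq\F_j$ be the smallest of the fields $\Q(\chi_j(\Lambda))$, with $\Lambda$ of finite index in $\Gamma$. It is a number field (see Lemma~\ref{algebra}), and $K_{(1,0)}$ is the invariant trace field. For $t\in K_j$, put
\[ H(t)=\prod\nolimits_v\max(1,|t|_v)^{d_v},\qquad d_v=[(K_j)_v:\Q_v]/[\F_j:\R], \]
where $|\cdot|_v$ extends the usual absolute value of $\Q_v$. With this normalization the place $v_0$ given by $K_j\subseteq\F_j$ contributes $\asymp e^{m_j\ell(\gamma)/2}$ to $H(\chi_j(\gamma))$. We define the \emph{height exponent} $\kappa_j$ as the infimum of all $c$ for which
\begin{equation}\label{kappa-def}
\limsup_{x\to\infty}\frac1x\log\big|\big\{[\gamma]\text{ primitive}:\ell(\gamma)\leqslant x,\ \chi_j(\gamma)\in K_j,\ H(\chi_j(\gamma))\leqslant e^{cm_jx/2}\big\}\big|=2.
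\end{equation}
Thus $\kappa_j-1$ measures the growth of denominators and Galois conjugates along typical geodesics.

For a finite non-empty set $\cJ$ of types and $\xi\in\prod_{j\in\cJ}\F_j$, write $|\xi|=\max_j|\xi_j|^{1/m_j}$ and
\[ S(I,J;\xi)=\sump_{\ell(\gamma)\in I,\ \hol(\gamma)\in J}e\Big(\sum\nolimits_{j\in\cJ}\re\xi_j\chi_j(\gamma)\Big). \]

\begin{theorem}\label{range}
Let $\Gamma$ be arbitrary, and let $\kappa=\min_{j\in\cJ}\kappa_j$.
\begin{itemize}
\item[(a)] For every $\epsilon>0$ there is $\delta>0$ such that $S(I,J;\xi)\ll_{\Gamma,\cJ,\epsilon}e^{(2-\delta)x}$ for all intervals $I\subseteq[0,x]$, $J\subseteq\R/2\pi\Z$ and all $\xi$ with
\[ e^{(-1+\epsilon)x/2}\leqslant|\xi|\leqslant e^{(\kappa-1-\epsilon)x/2}. \]
\item[(b)] Statement \textnormal{(a)} becomes false if $\kappa$ is replaced by any larger number.
\item[(c)] We have $1\leqslant\kappa_j<\infty$ for every type $j$, and $\kappa_j>1$ if $\Gamma$ is not arithmetic.
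\end{itemize}
\end{theorem}

The closest earlier work concerns random walks on tori. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, and in greater generality He and de~Saxc\'e \cite{HdS1,HdS2}, showed that a random product of integer matrices has large Fourier coefficients only near rational points, up to compact directions. For groups with integral entries, and with a random walk in place of the geodesic count, this is a statement of the same nature as Theorem~\ref{range}. Their proofs rest on discretized sum--product theorems, as do the Fourier decay estimates for limit sets in \cite{BD,LNP}; see \cite{LS} for a recent quantitative approach to the latter. We borrow from \cite{BFLM} the idea of spreading one large Fourier coefficient by the group action and by addition. Applying it at the \emph{first} frequency where cancellation fails lets us dispense with the discretized sum--product theorem, allow denominators, work with the counting measure, and identify the threshold as a height.

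\begin{remark}
Our results concern unions of very thin strips. They give no asymptotic in a single box smaller than those of \cite{DM}, and no improvement of the error term in \eqref{ambient}. The proof does not produce a value of $\delta$.
\end{remark}

\subsection{Overview}

For this sketch take $\cJ=\{(1,0)\}$. Let $\mu_N$ be the uniform probability measure on the lattice elements of norm at most $N$, viewed in $M_2(\CC)\simeq\R^8$. Let $c$ be the largest exponent such that $\hat\mu_N(g)$ has a power saving for $N^{\epsilon}\leqslant N|g|\leqslant N^{c-\epsilon}$. The spectral gap gives $c>0$, and our task is to prove that $c=\kappa$.

We use the definition of $c$ in both directions. Below the threshold, decay implies that sums of boundedly many elements of norm at most $Y$ are evenly spread down to the scale $Y^{1-c}$, so they take at least about $Y^{8c}$ values. Decay also makes the large values of $\hat\mu_N$ sparse. At the threshold there is a frequency $g$ with no decay, and it produces a large value at $yg$ for many such sums $y$. If $Y$ is a small power of $N$, Liouville's inequality keeps these frequencies apart, so many of the sums fall in a set of at most about $Y^{8c}$ values. The two bounds match. In Section~\ref{resonance-sec} we conclude that the sums fill an approximate group with essentially one element in each ball of radius $Y^{1-c}$.

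Such a set resembles a quasicrystal with many self-similarities. The self-similarities of a true quasicrystal are Pisot or Salem numbers, by theorems of Meyer \cite{Meyer} and Lagarias \cite{Lagarias}. Section~\ref{height-sec} proves an approximate, non-commutative version of this fact: many lattice elements of norm $Y$ have height at most $Y^{c+\epsilon}$. This gives $\kappa\leqslant c$. In Section~\ref{geodesic-sec} we pass from matrices to prime geodesics and obtain $c\leqslant\kappa$ from Minkowski's theorem.

\subsection{Notation}

Implied constants may depend on $\Gamma$, on $\cJ$, and on parameters declared fixed. The letter $\delta$ stands for a positive constant that may change between occurrences. We put $e(t)=e^{2\pi it}$, and $\sum^P$ runs over primitive classes. On $M_2(\CC)$ we use the Frobenius norm, so that $\|g\|^2=2\cosh d(o,go)$ for $g\in G$ and a base point $o\in\mathbb{H}^3$. We write $\Gamma_N=\{\gamma\in\Gamma:\|\gamma\|\leqslant N\}$, and similarly for subgroups. For a subset $X$ of an abelian group, $\Sigma_kX$ is the set of sums $y_1+\dots+y_k-y_{k+1}-\dots-y_{2k}$ with $y_i\in X$. For a probability measure $\sigma$, we write $\sigma^{(k)}$ for the law of this sum when the $y_i$ are independent with law $\sigma$.

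\section{Representations and lattice point counts}

\subsection{Background on groups and algebras}\label{background}

We realize $\rho_j$ on $\F_j^{n_j}$, with $n_j=(a+1)(b+1)$, using the action on Hermitian matrices when $a=b$. It extends to a multiplicative map on $M_2(\CC)$, given by homogeneous polynomials of degree $m_j$ in the entries and their conjugates, with algebraic coefficients. Put
\[ \rho=\bigoplus_{j\in\cJ}\rho_j,\qquad V=\prod_{j\in\cJ}V_j,\quad V_j=M_{n_j}(\F_j),\qquad \langle g,y\rangle=\sum_{j\in\cJ}\re\tr(g_jy_j). \]
Over $\R$, the $\rho_j$ are irreducible and pairwise inequivalent, with commutants $\F_j$. Hence $\rho(G)$ spans $V$, and by Borel's density theorem so does the image of any lattice. For a measure $\sigma$ on $V$ we set $\hat\sigma(g)=\int e(\langle g,y\rangle)\,\dd\sigma(y)$.

All distances in $V$ refer to the homogeneous norm
\[ |y|=\max\nolimits_j\|y_j\|_{\mathrm{op}}^{1/m_j}. \]
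It is subadditive and submultiplicative, and $|\rho(g)|\asymp\|g\|$. The ball $B(y,r)$ is convex and has volume proportional to $r^D$, where $D=\sum_jm_j\dim_\R V_j$. The singular elements of $V$ lie on an algebraic hypersurface invariant under scaling of each factor. Therefore, for $0<r\leqslant R$,
\begin{equation}\label{singular}
\text{the singular elements of $B(0,R)$ are covered by $\OO((R/r)^{D-1})$ balls of radius $r$.}
\end{equation}
If $B(y,r)$ contains no singular element, then $|y^{-1}|\leqslant1/r$.

By rigidity we may conjugate $\Gamma$ so that its entries lie in a number field \cite[Chapter 3]{MR}. For a subgroup $\Lambda$ of finite index, let $\cA$ and $\cA_j$ be the $\Q$-spans of $\rho(\Lambda)$ and $\rho_j(\Lambda)$. They are finite-dimensional $\Q$-algebras. Let $\mathbf{H}$ be the Zariski closure of $\rho(\Lambda)$ acting by left multiplication on the $\Q$-vector space $\cA$. We fix $\Lambda$ \emph{so that $\mathbf{H}$ is connected}. This choice is then also valid for every non-empty subset of $\cJ$. The map $\rho$ is injective on $\Gamma$, and we often omit it from the notation.

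\begin{lemma}\label{algebra}
\textnormal{(a)} The algebra $\cA_j$ is central simple over $K_j$, and its completion at $v_0$ is $V_j$.

\textnormal{(b)} The group $\mathbf{H}$ is semisimple, and $\cA=\prod_j\cA_j$.

\textnormal{(c)} If $\Gamma$ is not arithmetic, then for each $j$ there is a place $v\neq v_0$ of $K_j$ at which $\rho_j(\Lambda)$ is unbounded.
\end{lemma}

\begin{proof}
(a) A non-zero ideal of $\cA_j$ spans $V_j$ over $\R$, so the product of two such ideals is non-zero. Thus $\cA_j$ is simple. The surjection $\cA_j\otimes\R\to V_j$ identifies $V_j$ with an archimedean completion of $\cA_j$. Hence $\chi_j$ is the reduced trace, and the center is $\Q(\chi_j(\Lambda))$. Since $\mathbf{H}$ is connected, every subgroup of finite index in $\Lambda$ still spans $\cA$. So the center is the smallest field of this form.

(b) The complex Zariski closure of $\rho_j(\Lambda)$ is the image of $\SL_2\times\SL_2$ under $\mathrm{Sym}^a\otimes\mathrm{Sym}^b$. Up to conjugacy, this group is preserved by automorphisms of $\CC$, and it determines $j$. Now $\mathbf{H}(\CC)$ lies in a product of Galois conjugates of these groups and maps onto each, so it is semisimple. If the maps from $\cA$ onto $\cA_i$ and $\cA_j$ had the same kernel, then $\rho_i|_\Lambda$ and $\rho_j|_\Lambda$ would be Galois conjugate, whence $i=j$. The Chinese remainder theorem gives $\cA=\prod_j\cA_j$.

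(c) Take $\cJ=\{j\}$, and suppose that there is no such place. Then $\Lambda$ preserves a $\Z$-lattice in $\cA$, so it lies in $\mathbf{H}(\Z)$. Compact groups are real algebraic, so $\mathbf{H}(\R)$ has bounded image at every archimedean $v\neq v_0$. Its identity component therefore maps onto $\rho_j(G)$ with compact kernel. This means that $\Gamma$ is arithmetic.
\end{proof}

In particular $\cA\otimes\R=V\times V^{\perp}$, where $V^\perp$ is the product of the remaining archimedean completions. Fix a $\Q$-basis of $\cA$. Let $\|y\|_\infty$ be the largest absolute value of a coordinate of $y\in\cA\otimes\R$. For $y\in\cA$, let $\den(y)$ be the least common denominator of the coordinates, and put $\hgt(y)=\den(y)\max(1,\|y\|_\infty)$. Sums, products and inverses change $\hgt$ at most polynomially. Elements of $\Lambda_N$ have word length $\OO(\log N)$, so they have a common denominator $N^{\OO(1)}$. Together with Liouville's inequality, this gives a constant $A$, \emph{independent of $k$}, such that
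\begin{equation}\label{liouville}
\hgt(y)\ll_kN^A\quad\text{and}\quad|y|\gg_kN^{-A}\qquad(0\neq y\in\Sigma_k\Lambda_N).
\end{equation}
For $y\in\cA_j$, we let $|y|_v$ be the largest $v$-adic absolute value of a coordinate in a fixed $K_j$-basis, and we define $H(y)$ by the same formula as for scalars.

\subsection{Equidistribution and factorization in norm balls}

The next two lemmata are stated for $\Gamma$ and apply equally to $\Lambda$. The first is standard.

\begin{lemma}\label{counting}
For every Lipschitz function $w$ on $M_2(\CC)$ supported in $\|u\|\leqslant2$,
\[ \sum_{\gamma\in\Gamma}w(\gamma/N)=\frac1{\vol(\Gamma\backslash G)}\int_Gw(g/N)\,\dd g+\OO\big(\|w\|_{\mathrm{Lip}}N^{4-\delta}\big). \]
In particular, $|\Gamma_N|\asymp N^4$.
\end{lemma}

\begin{proof}
Put $f=w(\cdot/N)$, and average $\sum_\gamma f(g_1^{-1}\gamma g_2)$ over $g_1,g_2$ in the $\eta$-ball about the identity. This changes the sum by $\OO(\eta\|w\|_{\mathrm{Lip}}N^4)$. The average is a matrix coefficient of convolution by $f$ on $L^2(\Gamma\backslash G)$, between vectors of norm $\OO(\eta^{-3})$. The constants give the main term. On their complement, the spectral gap and the Kunze--Stein inequality bound the operator norm by $\OO(\|f\|_q)$ for some $q>1$; see \cite{GN}. Take $\eta$ to be a small negative power of $N$.
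\end{proof}

The second lemma substitutes for the convolution structure of a random walk.

\begin{lemma}\label{factorization}
Fix $R\geqslant1$ and $n\geqslant0$. There are $C,q$ with the following property. Let $w$ be smooth and supported in $R^{-1}\leqslant\|u\|\leqslant R$, and let $N=N_0\cdots N_n$ with $N_i\geqslant1$. Then $\gamma\mapsto w(\gamma/N)$ is an integral, against a measure of total variation $\OO(\|w\|_{C^q})$, of functions of the form
\[ \gamma\mapsto\sum_{b_0\cdots b_n=\gamma,\ b_i\in\Gamma_{CN_i}}\alpha_0(b_0)\cdots\alpha_n(b_n),\qquad|\alpha_i|\leqslant1. \]
\end{lemma}

\begin{proof}
The case $n=0$ is trivial, and we argue by induction. Put $N'=N/N_n$, and suppose that $w(\gamma/N)\neq0$. By the Cartan decomposition and cocompactness, there is $b\in\Gamma_{CN_n}$ with $\|\gamma b^{-1}\|\leqslant CN'$. Fix a smooth compactly supported $\phi\geqslant0$ equal to $1$ on $\|u\|\leqslant C$. Then
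\[ \Omega(\gamma):=\sum\nolimits_{b\in\Gamma_{CN_n}}\phi(\gamma b^{-1}/N')\geqslant1. \]
If $b$ contributes, then $b^{-1}o$ is within $2\log N_n+\OO(1)$ of $o$ and within $2\log N'+\OO(1)$ of $\gamma^{-1}o$, while $d(o,\gamma^{-1}o)=2\log N+\OO(1)$. Triangles in $\mathbb{H}^3$ are thin, so all such points $b^{-1}o$ are within $\OO(1)$ of each other. Hence $bb'^{-1}$ lies in a fixed finite set $E$ whenever $b$ and $b'$ both contribute.

Fix a smooth $\iota$ with $\iota(t)=1/t$ for $t\geqslant1$, and for $b\in\Gamma_{CN_n}$ define
\[ w_b(u)=w(ub/N_n)\,\phi(u)\,\iota\Big(\sum\nolimits_{h\in E,\ h^{-1}b\in\Gamma_{CN_n}}\phi(uh)\Big). \]
Then $w(\gamma/N)=\sum_bw_b(\gamma b^{-1}/N')$ for all $\gamma\in\Gamma$. The $w_b$ are supported in a fixed annulus, and $\|w_b\|_{C^q}\ll\|w\|_{C^q}$. With $\phi_1$ a cutoff to a slightly larger annulus, Fourier inversion on $\R^8$ gives
\[ w_b(u)=\int\hat w_b(\zeta)\,\phi_1(u)e(\zeta\cdot u)\,\dd\zeta,\qquad \hat w_b(\zeta)\ll\|w\|_{C^q}(1+\|\zeta\|)^{-q}. \]
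Apply the case $n-1$ to $\phi_1(u)e(\zeta\cdot u)$, whose $C^{q-9}$-norm is $\OO((1+\|\zeta\|)^{q-9})$, and take $\alpha_n(b)$ proportional to $\hat w_b(\zeta)$.
\end{proof}

\subsection{Non-concentration estimates}

From now on, $\mu_N$ is the uniform probability measure on $\Lambda_N$.

\begin{lemma}\label{escape}
There is $\delta_0>0$ such that:

\textnormal{(a)} every affine hyperplane of the $\Q$-vector space $\cA$ has $\mu_N$-measure $\OO(N^{-\delta_0})$, uniformly in the hyperplane;

\textnormal{(b)} if $\rho_j(\Lambda)$ is unbounded at $v$, then $\mu_N\{\gamma:|\rho_j(\gamma)|_v\leqslant N^{\delta_0}\}\ll N^{-\delta_0}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ act on a measure space $\mathcal{Y}$, preserving the measure, and let $\Pi$ be the projection of $L^2(\mathcal{Y})$ onto the invariant vectors. Suppose that every unit vector in $\ker\Pi$ is moved by at least $\lambda>0$ by some member of a fixed finite generating set. We claim that, for $f,f'\geqslant0$,
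\begin{equation}\label{transfer}
\int(\gamma f,f')\,\dd\mu_N(\gamma)\ll_\lambda(\Pi f,\Pi f')+N^{-\delta(\lambda)}\|f\|_2\|f'\|_2.
\end{equation}
Indeed, by Sunada's theorem \cite{Sunada}, the Laplacian on the flat bundle over $\Lambda\backslash\mathbb{H}^3$ with fiber $\ker\Pi$ has spectrum $\gg\lambda^2$. Integration over balls of radius $t$ is a function of this Laplacian, and so has norm $\ll e^{(2-\delta)t}$. Test it on the sections $z\mapsto\sum_\gamma\phi(\gamma^{-1}z)\gamma f$, where $\phi$ is the indicator of the unit ball about $o$. The resulting matrix coefficient is $\sum_\gamma k_t(\gamma)(\gamma f,f')$, where $k_t$ is bounded and non-negative. For $t=2\log N+2$, it is $\gg1$ on $\Lambda_N$ and supported on $\Lambda_{\OO(N)}$. Splitting off $\Pi f$ and $\Pi f'$ gives \eqref{transfer}.

(a) Let $\mathcal{Y}\subseteq\mathbf{H}(\mathbb{F}_p)$ be the reduction of $\Lambda$ modulo a large prime $p$. Since $\mathbf{H}$ is connected and semisimple, $|\mathcal{Y}|\gg p^{\dim\mathbf{H}}$ by Nori's theorem \cite{Nori}, and the Cayley graphs of these groups are expanders by the theorem of Salehi Golsefidy and Varj\'u \cite[Theorem~1]{SGV}. The differences of elements of $\Lambda$ span an ideal of $\cA$ with non-zero image in each $\cA_j$, hence all of $\cA$. So, for $p$ large, no primitive integral linear form on $\cA$ is constant on $\mathcal{Y}$. As $\mathbf{H}$ is absolutely irreducible modulo $p$, each level set of such a form contains a proportion $\OO(1/p)$ of $\mathcal{Y}$. Apply \eqref{transfer} to the indicators of the identity and of the level set. This bounds the measure of the hyperplane by $\OO(p^{-1}+p^{\dim\mathbf{H}}N^{-\delta})$, and we take $p$ near a small power of $N$.

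(b) Let $\mathcal{Y}$ be a simple module over the completion of $\cA_j$ at $v$, viewed as a $\Q_v$-vector space with Haar measure. The group $\Lambda$ acts with determinant one and unbounded image, and each of its finite index subgroups acts irreducibly. By Furstenberg's lemma \cite[Corollary 3.2.2]{Zimmer}, it preserves no probability measure on the projective space of $\mathcal{Y}$. Hence $L^2(\mathcal{Y})$ has no almost invariant vectors. If $f$ is the indicator of a ball about $0$, then $(\gamma f,f)\gg\max(1,|\rho_j(\gamma)|_v)^{-\dim\mathcal{Y}}$. The claim follows from \eqref{transfer} and Markov's inequality.
\end{proof}

\section{Character sums and the first resonance}\label{resonance-sec}

Call $c>0$ \emph{admissible} if for every $\epsilon>0$ there is $\delta>0$ such that
\[ \hat\mu_N(g)\ll_\epsilon N^{-\delta}\qquad\big(g\in V,\ N^\epsilon\leqslant N|g|\leqslant N^{c-\epsilon}\big). \]
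In this section we draw additive consequences from admissibility, and then from its failure.

\begin{lemma}\label{base}
Some $c>0$ is admissible.
\end{lemma}

\begin{proof}
Let $T=N|g|\in[N^\epsilon,N^c]$, with $c$ small. By Lemma~\ref{counting}, with the edge of the ball smoothed, we may replace $\mu_N$ by normalized Haar measure at the cost of $\OO(N^{-\delta})$. In Cartan coordinates, again up to $\OO(N^{-\delta})$, the resulting integral is
\[ \iint_{\SU_2\times\SU_2}\int_0^1e\big(\langle g,\rho(Nuk_1Ek_2)\rangle\big)\,4u^3\,\dd u\,\dd k_1\,\dd k_2,\qquad E=\big(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\big). \]
The images of the matrices of rank one span an ideal of $V$ with non-zero projection to each factor, hence all of $V$. The phase is therefore a polynomial in $u$ without constant term, one of whose coefficients is a polynomial in $(k_1,k_2)$ of bounded degree and supremum $\gg T$. By the Remez inequality, this coefficient exceeds $T^{1/2}$ outside a set of measure $\OO(T^{-\delta})$. Off that set, van der Corput's lemma bounds the inner integral by $\OO(T^{-\delta})$.
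\end{proof}

Let $c^\ast\in(0,\infty]$ be the supremum of the admissible exponents. If it is finite, then it is itself admissible.

\subsection{Flat measures}\label{flat-sec}

Fix an admissible $c$. Here and in Section~\ref{height-sec}, $N$ tends to infinity through an unbounded set, and every object not called fixed may depend on $N$. We write $X\lessapprox Y$ for $X\leqslant N^{\oo(1)}Y$, also for measures. A \emph{scale} is a quantity $N^{\theta+\oo(1)}$ with $\theta>0$ fixed. A finitely supported probability measure $\sigma$ on $V$ is \emph{flat at the scale $Y$} if it is supported in $B(0,\OO(Y))$, and for every fixed $\epsilon>0$ there is $\delta>0$ with
\begin{equation}\label{flat}
\hat\sigma(g)\ll N^{-\delta}\qquad\big(N^\epsilon\leqslant Y|g|\leqslant N^{-\epsilon}Y^c\big).
\end{equation}
Thus $\mu_Y$ is flat at the scale $Y$.

\begin{lemma}\label{sums}
Let $\sigma$ be flat at the scale $Y$, and fix $\epsilon>0$. For every sufficiently large fixed $k$ and all large $N$:
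\begin{itemize}
\item[(a)] Every ball of radius $Y^{1-c}$ has $\sigma^{(k)}$-measure at most $N^\epsilon Y^{-cD}$. Moreover, if $\sigma(X)\gtrapprox1$, then $\Sigma_kX$ contains $N^{-\epsilon}Y^{cD}$ points that are $3Y^{1-c}$-separated.
\item[(b)] The support of $\sigma^{(k)}$ meets $B(y,N^\epsilon Y^{1-c})$ whenever $|y|\leqslant N^{-\epsilon}Y$.
\item[(c)] If $\eta\gtrapprox1$, then a $Y^{-1}$-separated set on which $|\hat\sigma|\geqslant\eta$ has $\lessapprox1$ points in each ball of radius $Y^{c-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use \eqref{flat} with a much smaller parameter $\epsilon'$ in place of $\epsilon$.

(a) Put $r=N^{\epsilon'}Y^{1-c}$. Majorizing a ball by a function whose Fourier transform is supported in $B(0,1/r)$ gives
\[ \sigma^{(k)}(B(y,r))\ll r^D\int_{|g|\leqslant1/r}|\hat\sigma(g)|^{2k}\,\dd g\ll N^{2D\epsilon'}Y^{-cD}+N^{-2k\delta}. \]
For large $k$ this proves the first claim with room to spare. The second follows because $\sigma^{(k)}(\Sigma_kX)\gtrapprox1$.

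(b) Put $r=N^{2\epsilon'}Y^{1-c}$. Let $\psi_r$ be the dilate to $B(0,r)$ of a fixed smooth probability density with non-negative Fourier transform. Then
\[ (\sigma^{(k)}\star\psi_r)(y)=\int_V|\hat\sigma(g)|^{2k}\hat\psi_r(g)\cos(2\pi\langle g,y\rangle)\,\dd g. \]
On $Y|g|\leqslant N^{\epsilon'}$ the cosine exceeds $\frac12$, so this range contributes $\gg Y^{-D}$. The range covered by \eqref{flat} contributes $\oo(Y^{-D})$ for large $k$. In the remaining range $r|g|\geqslant N^{\epsilon'}$, and the contribution is negligible by the decay of $\hat\psi_r$. So the convolution is positive at $y$.

(c) This is the Hal\'asz--Montgomery argument. The points in one ball split into $\OO(N^{2D\epsilon'})$ classes, within each of which all non-zero differences lie in the range \eqref{flat}. If a class has $n$ points, then Cauchy--Schwarz gives $(n\eta)^2\leqslant n+\OO(n^2N^{-\delta})$, so $n\leqslant2\eta^{-2}$. Finally, $\epsilon'$ is arbitrary.
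\end{proof}

For a real bilinear form $\cB(y,z)=\sum_j\cB_j(y_j,z_j)$ on $V$, we write $|\cB|=\max_j\|\cB_j\|^{1/m_j}$.

\begin{lemma}\label{bilinear}
Let $\sigma_1,\sigma_2$ be flat at the scales $Y_1,Y_2$, and put $Y=Y_1Y_2$. For every fixed $\epsilon>0$ there is $\delta>0$ such that
\[ \iint\alpha(y)\beta(z)e(\cB(y,z))\,\dd\sigma_1(y)\,\dd\sigma_2(z)\ll N^{-\delta} \]
whenever $|\alpha|,|\beta|\leqslant1$ and $N^\epsilon\leqslant Y|\cB|\leqslant N^{-\epsilon}Y^c$. In particular, if $y$ and $z$ are independent with laws $\lessapprox\sigma_1$ and $\lessapprox\sigma_2$, then the law of $yz$ is flat at the scale $Y$.
\end{lemma}

\begin{proof}
Call the integral $S$. Two applications of H\"older's inequality give
\[ |S|^{4k^2}\leqslant\iint e(\cB(y,z))\,\dd\sigma_1^{(k)}(y)\,\dd\sigma_2^{(k)}(z). \]
Diagonalize each $\cB_j$ in a pair of orthonormal bases, and divide the coordinates on $V_j$ by $Y_1^{m_j}$ and $Y_2^{m_j}$. Then $\cB=\sum_iT_iy_iz_i$, with $T_i\geqslant0$ and $y_i,z_i\ll1$. The double large sieve \cite[Lemma 2.4]{BI} bounds the square of the last integral by $\OO(p_1p_2\prod_i(1+T_i))$. Here $p_l$ is the probability that two independent samples of $\sigma_l^{(k)}$ differ by $\OO(1/(1+T_i))$ in the $i$th coordinate for every $i$. We estimate $p_l$ by Lemma~\ref{sums}(a), with a parameter $\epsilon'$. Writing $m(i)=m_j$ for the coordinates on $V_j$, we obtain
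\[ |S|^{8k^2}\ll N^{2\epsilon'}\prod_i\Big(\frac1{1+T_i}+Y_1^{-cm(i)}+Y_2^{-cm(i)}+\frac{1+T_i}{Y^{cm(i)}}\Big). \]
Now $\max_iT_i^{1/m(i)}=Y|\cB|$. So every factor is $\OO(1)$, and the factor at which the maximum is attained is bounded by a negative power of $N$ that does not depend on $\epsilon'$. Take $\epsilon'$ small enough. For the last claim, use $\cB(y,z)=\langle g,yz\rangle$.
\end{proof}

\subsection{Passage to approximate groups}

For the rest of this section and in Section~\ref{height-sec}, we assume that $c^\ast$ is finite and take $c=c^\ast$. No larger exponent is admissible, so a diagonal argument gives a sequence $N\to\infty$ and frequencies $g\in V$ with
\begin{equation}\label{resonance}
|\hat\mu_N(g)|\gtrapprox1,\qquad|g|=N^{c-1+\oo(1)}.
\end{equation}

Whenever $|\hat\mu_N(g)|\gtrapprox1$, and $\theta_0,\dots,\theta_n>0$ are fixed with sum $1$, there are scales $N_i=N^{\theta_i+\oo(1)}$ and coefficients $|\alpha_i|\leqslant1$ such that
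\begin{equation}\label{multilinear}
\Big|\int\alpha_0(b_0)\cdots\alpha_n(b_n)\,e(\langle g,b_0\cdots b_n\rangle)\,\dd\mu_{N_0}(b_0)\cdots\dd\mu_{N_n}(b_n)\Big|\gtrapprox1.
\end{equation}
To see this, use Lemma~\ref{counting} to smooth the edge of the ball and to remove a ball about the origin, on a relative scale $N^{-\oo(1)}$ that alters the sum by at most half. Then select a piece of a smooth dyadic partition and apply Lemma~\ref{factorization}.

We will also use the following consequence of H\"older's inequality. For probability measures $\sigma,\lambda$ on $V$ and $|\alpha|\leqslant1$,
\begin{equation}\label{holder}
\Big(\int|\widehat{\alpha\sigma}(h)|\,\dd\lambda(h)\Big)^{2k}\leqslant\int|\hat\sigma(h)|\,\dd\lambda^{(k)}(h).
\end{equation}
Our first step is to make the dominant part of $g$ well conditioned.

\begin{lemma}\label{conditioning}
There are a non-empty set $\cJ'\subseteq\cJ$, a number $c'<c$, and a sequence as in \eqref{resonance}, such that the components $g'$ and $g''$ of $g$ on $\cJ'$ and $\cJ\setminus\cJ'$ satisfy
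\[ |g'|\lessapprox N^{c-1},\qquad|g'^{-1}|\lessapprox N^{1-c},\qquad|g''|\lessapprox N^{c'-1}. \]
\end{lemma}

\begin{proof}
Pass to a subsequence along which each $\log\|g_j\|_{\mathrm{op}}/(m_j\log N)$ converges in $[-\infty,c-1]$. Let $\cJ'$ consist of the $j$ with limit $c-1$. The first and third bounds then hold.

Fix a small $\theta>0$, and apply \eqref{multilinear} with exponents $(\theta,1-2\theta,\theta)$. Put $Y=N_0N_2$, and let $\lambda$ be the law of $b_2gb_0$. Since $\langle g,b_0b_1b_2\rangle=\langle b_2gb_0,b_1\rangle$, \eqref{holder} shows for each fixed $k$ that $|\hat\mu_{N_1}(h)|\gtrapprox1$ on a set of $\lambda^{(k)}$-measure $\gtrapprox1$.

Let $u=(g_j/\|g_j\|_{\mathrm{op}})_{j\in\cJ'}$. For $y$ supported on $\cJ'$, the form $(b_2,b_0)\mapsto\langle y,b_2ub_0\rangle$ has size $\asymp|y|$. By Lemma~\ref{bilinear}, the law of $b_2ub_0$ on $\prod_{j\in\cJ'}V_j$ is flat at the scale $Y$. By Lemma~\ref{sums}(a) and \eqref{singular}, for large $k$ the corresponding signed sum lies within $Y^{1-c}$ of a singular element with probability $\OO(Y^{-c/2})$. Hence there is $h$ with
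\[ |\hat\mu_{N_1}(h)|\gtrapprox1,\quad|h'|\lessapprox YN^{c-1},\quad|h'^{-1}|\lessapprox Y^{c-1}N^{1-c},\quad|h''|\lessapprox YN^{c'-1}. \]
Replace $(N,g)$ by $(N_1,h)$, and let $\theta\to0$ sufficiently slowly.
\end{proof}

\emph{Until the end of Section~\ref{height-sec}, the symbols $V$, $V^\perp$, $\cA$, $D$ refer to $\cJ'$.} The space attached to $\cJ$, which contains $g$, is denoted by $\tilde V$. Flat measures on $\tilde V$ project to flat measures on $V$.

We write $X\prec P$ if $X$ is covered by $\lessapprox1$ translates of $P$. An \emph{approximate group} is a finite symmetric set $P\subseteq\cA$ containing $0$ with $P+P\prec P$.

\begin{lemma}\label{energy}
There is $\theta^\ast\in(0,1)$ with the following property. Let $Y\leqslant N^{\theta^\ast}$ and $Y'$ be scales with $YY'=N^{1+\oo(1)}$. Let $\sigma$ be a measure on $\tilde V$ that is flat at the scale $Y'$, and let $|\alpha|\leqslant1$. Let $\lambda$ be a probability measure on $\Lambda_Y$ that is $\lessapprox$ a measure flat at the scale $Y$. Suppose that $|\widehat{\alpha\sigma}(yg)|\gtrapprox1$ on the support of $\lambda$. Then there is an approximate group $P$ with $|P|\lessapprox Y^{cD}$, a translate of which has $\lambda$-measure $\gtrapprox1$.
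\end{lemma}

\begin{proof}
Fix $k$, and first form $\lambda^{(k)}$ in $\tilde V$. By \eqref{holder}, there is a subset $X$ of its support, of measure $\gtrapprox1$, on which $|\hat\sigma(yg)|\gtrapprox1$. For $y\in X$, the component of $yg$ on $\cJ'$ has norm $\lessapprox YN^{c-1}\lessapprox Y^cY'^{\,c-1}$. The other component has norm at most $Y'^{\,c-1}$ if $\theta^\ast$ is small. So $Xg$ is covered by $\lessapprox Y^{cD}$ balls of radius $Y'^{\,c-1}$.

If $y_1,y_2\in X$ have distinct projections to $V$, then \eqref{liouville} and Lemma~\ref{conditioning} give $|y_1g-y_2g|\gtrapprox Y^{-A}N^{c-1}$. This exceeds $1/Y'$ if $\theta^\ast$ is small. By Lemma~\ref{sums}(c), the projection of $X$ to $V$ has $\lessapprox Y^{cD}$ elements.

Now form $\lambda^{(k)}$ in $V$. Its largest atom is at $0$. Combining what we have just shown with Lemma~\ref{sums}(a), we find that for each fixed $\epsilon>0$ and all large fixed $k$,
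\[ Y^{-cD}\lessapprox\lambda^{(k)}(0)\lessapprox N^\epsilon Y^{-cD}. \]
Let $k\to\infty$ sufficiently slowly, and put $\nu=\lambda^{(k)}$. Then $\|\nu\|_2^2=\lambda^{(2k)}(0)$ and $\|\nu\star\nu\|_2^2=\lambda^{(4k)}(0)$ are both $Y^{-cD}N^{\oo(1)}$.

We apply the Balog--Szemer\'edi--Gowers theorem in the weighted form introduced by Bourgain and Gamburd \cite{BG}; see \cite[Lemma 1.4.1]{Tao}. It says that if $\nu$ is a finitely supported symmetric probability measure and $\|\nu\star\nu\|_2\geqslant\|\nu\|_2/R$ with $R\geqslant2$, then there is an $R^{\OO(1)}$-approximate group of size at most $R^{\OO(1)}\|\nu\|_2^{-2}$, a translate of which has $\nu$-measure at least $R^{-\OO(1)}$. Here $R\lessapprox1$. Since $\nu$ is an average of translates of $\lambda$, the lemma follows.
\end{proof}

Applying Lemma~\ref{energy} at three nested scales makes the approximate groups compatible with multiplication. The use of covering relations for this purpose goes back to \cite{BKT}.

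\begin{prop}\label{structure}
Fix $\theta_1,\theta_2,\theta_3>0$ with sum less than $\theta^\ast$. There are scales $N_i=N^{\theta_i+\oo(1)}$, sets $B_i\subseteq\Lambda_{N_i}$ with $\mu_{N_i}(B_i)\gtrapprox1$, and an approximate group $P$ such that:
\begin{itemize}
\item[(a)] every ball of radius $(N_1N_2N_3)^{1-c}$ contains $\lessapprox1$ elements of $P$;
\item[(b)] for each fixed $k$ we have $b_1b_2\Sigma_kB_3\prec P$, uniformly in $b_1\in B_1$ and $b_2\in B_2$.
\end{itemize}
\end{prop}

\begin{proof}
Take \eqref{multilinear} with $n=3$ and $\theta_0=1-\theta_1-\theta_2-\theta_3$. For $1\leqslant i\leqslant4$, let $F_i(h)$ be the average of $\alpha_0(b_0)\cdots\alpha_{i-1}(b_{i-1})e(\langle h,b_0\cdots b_{i-1}\rangle)$. Then
\begin{equation}\label{descent}
|F_4(g)|\gtrapprox1,\qquad|F_{i+1}(h)|\leqslant\int|F_i(bh)|\,\dd\mu_{N_i}(b).
\end{equation}
For $i\leqslant3$, put $Y_i=N_i\cdots N_3$, and let $\sigma_i$ be the law of $b_i\cdots b_3$. By Lemma~\ref{bilinear}, $\sigma_i$ is flat at the scale $Y_i$, and $F_i$ has the form $\widehat{\alpha\sigma}$ required in Lemma~\ref{energy}.

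Starting from the point mass $\lambda_4$ at the identity, we construct probability measures $\lambda_i\lessapprox\sigma_i$, for $i=3,2,1$, with $|F_i(yg)|\gtrapprox1$ on the support of $\lambda_i$. Given $\lambda_{i+1}$, let $(b,y)$ have law $\mu_{N_i}\times\lambda_{i+1}$. By \eqref{descent}, the mean of $|F_i(byg)|$ is $\gtrapprox1$. Condition on the event that it is at least half its mean, and apply Lemma~\ref{energy} to the law of $by$. We get an approximate group $P_i$ with $|P_i|\lessapprox Y_i^{cD}$, and a translate $t_i+P_i$ that contains $by$ with conditional probability $\gtrapprox1$. Let $\lambda_i$ be the law of $by$ conditioned on both events. By Fubini's theorem, there is a set $B_i$ with $\mu_{N_i}(B_i)\gtrapprox1$ such that, uniformly for $b\in B_i$, the set
\[ X_b=\{y\in\operatorname{supp}\lambda_{i+1}:by\in t_i+P_i\} \]
has $\lambda_{i+1}$-measure $\gtrapprox1$. In particular $B_3\subseteq t_3+P_3$, so $\Sigma_kB_3\prec P_3$.

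Now let $i\leqslant2$ and $b\in B_i$, and fix $\epsilon>0$. For a suitable fixed $k$, Lemma~\ref{sums}(a) gives $|\Sigma_kX_b|\geqslant N^{-\epsilon}Y_{i+1}^{cD}$. Since $\Sigma_kX_b\subseteq\Sigma_kP_{i+1}$, we get
\[ |P_{i+1}+\Sigma_kX_b|\lessapprox N^\epsilon|\Sigma_kX_b|. \]
By Ruzsa's covering lemma \cite[Lemma 2.14]{TV}, $P_{i+1}$ is covered by $\lessapprox N^\epsilon$ translates of $\Sigma_{2k}X_b$. But $b\Sigma_{2k}X_b\subseteq\Sigma_{2k}P_i\prec P_i$. As $\epsilon$ is arbitrary, $bP_{i+1}\prec P_i$. This proves (b) with $P=P_1$.

Finally, $\sigma_1(t_1+P)\gtrapprox1$. So for large fixed $k$ the set $\Sigma_kP$ contains $N^{-\epsilon}Y_1^{cD}$ points that are $3Y_1^{1-c}$-separated. The translates of $P\cap B(y,Y_1^{1-c})$ by these points are disjoint, and they lie in $P+\Sigma_kP$, which has $\lessapprox Y_1^{cD}$ elements. This proves (a).
\end{proof}

\section{Passage to heights}\label{height-sec}

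We now show that the elements of $B_2$ have small height. In Proposition~\ref{structure} we take $\theta_3=(D+5)\theta_1/c$, and we write
\[ W=N_1,\qquad Z=N_2,\qquad U=N_3,\qquad\varrho=(WZ)^{1-c},\qquad Q_k=\Sigma_k(B_1B_2). \]
Eventually $W$ will be a very small power of $Z$. Exponents written as $\OO(1)$ in this section depend only on $\Gamma$ and $\cJ$, and \emph{not on $k$, $\theta_1$ or $\theta_2$}. All statements are for large $N$.

\begin{lemma}\label{small}
There is $\Delta=W^{\OO(1)}$ such that the following holds for each fixed $k$. If $y,s\in Q_k$ have norm at most $W\varrho$ and $s$ is invertible, then $\hgt(s^{-1}y)\leqslant\Delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{sums}(a), for some fixed $l$ the set $\Sigma_lB_3$ has a $3U^{1-c}$-separated subset $X$ with $|X|\geqslant U^{cD}/W$. Consider the elements $yp-sp'$ with $p,p'\in X$. By Proposition~\ref{structure}(b), they are covered by $\lessapprox1$ translates of $P$. They have norm
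\[ \ll W\varrho U=WU^c\cdot(WZU)^{1-c}. \]
By Proposition~\ref{structure}(a), they therefore take $\lessapprox(WU^c)^D$ values.

Some value is then taken by at least $U^{cD}W^{-D-3}$ pairs $(p,p')$. These have distinct first entries, since $s$ is invertible. Fix one of them, $(p_0,p_0')$. By \eqref{singular}, $p-p_0$ is singular for only $\OO(U^{c(D-1)})=\OO(U^{cD}W^{-D-4})$ of them. For any of the others,
\[ s^{-1}y=(p'-p_0')(p-p_0)^{-1}, \]
and the claim follows from \eqref{liouville}.
\end{proof}

Fix $0<\beta<\frac12$ with $2\beta D<\delta_0$, where $\delta_0$ is as in Lemma~\ref{escape}, and put $R=W^{1-\beta}Z$. The law of a product of uniform elements of $B_1$ and $B_2$ is flat at the scale $WZ$, by Lemma~\ref{bilinear}. So Lemma~\ref{sums}(b) gives a fixed $k$ and a rounding map
\[ f:B(0,R)\to Q_k,\qquad|f(y)-y|\leqslant W^\beta\varrho, \]
which we take to be the identity on $Q_k\cap B(0,R)$. We assume that $\theta_1<c\theta_2$, so that $2W^\beta\varrho\leqslant R$. Let $s$ be the image under $f$ of the central element with components $(2W^\beta\varrho)^{m_j}$. Then $s$ is invertible, with
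\begin{equation}\label{s-size}
|s|\leqslant3W^\beta\varrho,\qquad|s^{-1}|\leqslant1/\varrho.
\end{equation}

The map $f$ is additive up to errors to which Lemma~\ref{small} applies. The next lemma turns this into information about large elements of $Q_k$. Part (a) is a local form of Hyers' theorem on approximately additive maps \cite{Hyers}. Part (b) uses the majority argument of Blum, Luby and Rubinfeld \cite{BLR}, one prime power at a time.

\begin{lemma}\label{additive}
\textnormal{(a)} Fix $r$. Let $y_1,\dots,y_r\in Q_k\cap B(0,R/r)$ and $\alpha_i\in[-1,1]$, and suppose that $\sum_i\alpha_iy_i=0$ in $V$. Then $\|\sum_i\alpha_is^{-1}y_i\|_\infty\ll\Delta$, where this sum is formed in $\cA\otimes\R$.

\textnormal{(b)} Every $y\in Q_k\cap B(0,R)$ satisfies $\den(s^{-1}y)\leqslant\Delta^{12}$.
\end{lemma}

\begin{proof}
(a) Put $\phi=s^{-1}f$, with values in $\cA\otimes\R$. By Lemma~\ref{small},
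\begin{equation}\label{quasi}
\|\phi(y+y')-\phi(y)-\phi(y')\|_\infty\leqslant\Delta\qquad(y,y',y+y'\in B(0,R)).
\end{equation}
Given $y\in B(0,R)$, the function $E(\alpha)=\phi(\alpha y)-\alpha\phi(y)$ is bounded on $[0,1]$. By \eqref{quasi}, it satisfies $E(\alpha)=\frac12E(2\alpha)+\OO(\Delta)$ for $\alpha\leqslant\frac12$, and $E(\alpha)=-E(1-\alpha)+\OO(\Delta)$. Hence $\sup\|E\|_\infty\leqslant\frac12\sup\|E\|_\infty+\OO(\Delta)$, so $E\ll\Delta$. Since $\phi(0)=0$, the same bound follows on $[-1,0]$. Therefore
\[ \sum\nolimits_i\alpha_is^{-1}y_i=\sum\nolimits_i\phi(\alpha_iy_i)+\OO(\Delta)=\phi(0)+\OO(\Delta). \]

(b) Choose an integer $T$ with $|y/T|\leqslant\varrho$, and define $F:\Z\to\cA$ by
\[ F(qT+i)=s^{-1}\big(qy+f(iy/T)\big)\qquad(q\in\Z,\ 0\leqslant i<T). \]
The quantities
\[ \partial(i,i')=F(i+i')-F(i)-F(i'),\qquad\partial'(i)=F(i+1)-F(i) \]
depend only on $i,i'$ modulo $T$. Each is $s^{-1}$ times an element of $Q_{4k}$ of norm at most $3W^\beta\varrho$. By Lemma~\ref{small}, their denominators are at most $\Delta$.

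Let $i,i'$ be independent and uniform modulo $T$, and let $q$ be a prime power. We claim that
\begin{equation}\label{blr}
\mathbf{1}\big[q\mid\den(s^{-1}y)\big]\leqslant6\,\mathbb{P}\big[q\mid\den\partial(i,i')\big]+6\,\mathbb{P}\big[q\mid\den\partial'(i)\big].
\end{equation}
We may assume that both probabilities are less than $\frac16$. Work modulo the subgroup of elements of $\cA$ whose denominator is not divisible by $q$. For each $n\in\Z$, the expression
\[ \big(F(n+i)-F(i)\big)-\big(F(n+i')-F(i')\big)=\partial(n+i',i)-\partial(n+i,i') \]
vanishes with probability greater than $\frac23$. So $F(n+i)-F(i)$ takes a single value $\Phi(n)$ with probability greater than $\frac23$. Given $n$ and $n'$, some $i$ therefore satisfies all three of
\begin{gather*}
F(n+i)-F(i)=\Phi(n),\qquad F(n'+n+i)-F(n+i)=\Phi(n'),\\
F(n'+n+i)-F(i)=\Phi(n+n').
\end{gather*}
Hence $\Phi$ is additive. Our assumption on $\partial'$ gives $\Phi(1)=0$. Thus $s^{-1}y=\Phi(T)=0$ in the quotient, which proves \eqref{blr}. Summing \eqref{blr} over all $q=p^l$ with weight $\log p$ gives $\log\den(s^{-1}y)\leqslant12\log\Delta$.
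\end{proof}

\begin{prop}\label{heights}
Suppose that $c^\ast<\infty$. Then there is $j\in\cJ$ with the following property. For every $\epsilon>0$, along a sequence $Z\to\infty$,
\[ \mu_Z\big\{\gamma:H(\rho_j(\gamma))\leqslant Z^{m_j(c^\ast+\epsilon)}\big\}\geqslant Z^{-\oo(1)}. \]
\end{prop}

\begin{proof}
Some ball of radius $W^{1-2\beta}$ meets $B_1$ in a set of $\mu_W$-measure $\gtrapprox W^{-2\beta D}$. By Lemma~\ref{escape}(a), this set lies in no affine hyperplane of $\cA$. So there is a $\Q$-basis $z_1,\dots,z_r$ of $\cA$ with $z_i\in B_1-B_1$ and $|z_i|\leqslant2W^{1-2\beta}$. Let $\gamma\in B_2$, and put $y_i=z_i\gamma$. These elements lie in $Q_k\cap B(0,R/r)$.

Let $\omega$ be a member of the fixed $\Q$-basis of $\cA$. By \eqref{liouville} and Cramer's rule, $\omega$ is a rational combination of the $z_i$ with denominators at most $W^{\OO(1)}$. So Lemma~\ref{additive}(b) gives
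\[ \den(s^{-1}\omega\gamma)\leqslant W^{\OO(1)}. \]
Similarly, the component of $\omega$ in $V^\perp$ is a real combination $\sum_i\alpha_iz_i$ with $|\alpha_i|\leqslant W^{\OO(1)}$. For these coefficients, $\sum_i\alpha_iy_i$ vanishes in $V$. After rescaling the $\alpha_i$, Lemma~\ref{additive}(a) shows that the component of $s^{-1}\omega\gamma$ in $V^\perp$ has size at most $W^{\OO(1)}$. Finally, \eqref{s-size} gives $|s^{-1}\omega\gamma|\leqslant Z^cW^{\OO(1)}$ in $V$.

Take any $j\in\cJ'$. Call a vector in a fixed $K_j$-vector space \emph{controlled} if its denominator and its sizes at the archimedean places $v\neq v_0$ are at most $W^{\OO(1)}$, and its size at $v_0$ is at most $Z^{cm_j}W^{\OO(1)}$. Fixed $K_j$-linear maps preserve this property. We have shown that the endomorphism $y\mapsto s_j^{-1}y\rho_j(\gamma)$ of $\cA_j$ is controlled. Since $\cA_j$ is central simple,
\[ \mathrm{End}_{K_j}(\cA_j)\simeq\cA_j\otimes_{K_j}\cA_j^{\mathrm{op}}, \]
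so $s_j^{-1}\otimes\rho_j(\gamma)$ is controlled. Hence so is $u\rho_j(\gamma)$, where $u\in K_j$ is any non-zero coordinate of $s_j^{-1}$.

The reduced norm of $u\rho_j(\gamma)$ is $u^{n_j}$. So $|u|_v\ll|u\rho_j(\gamma)|_v$ for every $v$, with constant $1$ for almost all $v$. By the product formula,
\[ H(\rho_j(\gamma))=\prod\nolimits_v\max\big(|u|_v,|u\rho_j(\gamma)|_v\big)^{d_v}\leqslant Z^{cm_j}W^{\OO(1)}. \]
This holds for every $\gamma\in B_2$. It remains to choose $\theta_2=\theta^\ast/2$ and then $\theta_1$ small enough in terms of $\epsilon$.
\end{proof}

\section{Weyl sums over prime geodesics}\label{geodesic-sec}

We return to the original set $\cJ$, and prove the results stated in the introduction.

\subsection{Passage from matrices to geodesics}

If the axis of a loxodromic $g\in G$ is at distance $r$ from $o$, then
\begin{equation}\label{axis}
\cosh2r=\frac{2\|g-\frac12(\tr g)1\|^2}{|(\tr g)^2-4\det g|}.
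\end{equation}
Indeed, the traceless part of $g$ is a scalar multiple of the half-turn about the axis, and the half-turn moves $o$ by $2r$. The right-hand side is unchanged when $g$ is scaled.

\begin{prop}\label{geodesic-sums}
Theorem~\ref{range}\textnormal{(a)} holds with any admissible $c$ in place of $\kappa$.
\end{prop}

\begin{proof}
Let $w$ be smooth and supported in a fixed annulus. Apply Lemma~\ref{factorization} to $\Gamma$ with $N_0=N_1=N^{1/2}$. Split the two variables into cosets $\gamma_0\Lambda$ and $\Lambda\gamma_1$, and apply Lemma~\ref{bilinear} to the forms $\langle g,\gamma_0yz\gamma_1\rangle$. This gives
\begin{equation}\label{smooth-sum}
\sum_{\gamma\in\Gamma}w(\gamma/N)e(\langle g,\rho(\gamma)\rangle)\ll\|w\|_{C^q}N^{4-\delta}\qquad\big(N^{\epsilon/2}\leqslant N|g|\leqslant N^{c-\epsilon/2}\big).
\end{equation}
We take $g_j$ to be the scalar $\xi_j$. Then $|g|=|\xi|$, and $F(\gamma)=e(\langle g,\rho(\gamma)\rangle)$ is the class function summed in $S(I,J;\xi)$.

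Discard the classes with $\ell(\gamma)\leqslant(1-\epsilon')x$, and cut the rest of $I$ into pieces of length at most one. It then suffices to treat $I\subseteq[x'-1,x']$ with $(1-\epsilon')x\leqslant x'\leqslant x$. For small $\epsilon'$, the condition in \eqref{smooth-sum} holds with $N=e^{x'/2}$.

Let $f$ be a smoothing of the indicator of $I\times J$ on the scale $\eta$. By \eqref{ambient}, inserting $f$ in place of the indicator changes the sum by $\OO(\eta e^{2x}+e^{5x/3})$. We can write $f(\ell(\gamma),\hol(\gamma))/\ell(\gamma)=\Phi(\tr\gamma/N)$, where $\Phi$ is supported in $\frac14\leqslant|t|\leqslant4$ and $\|\Phi\|_{C^q}\ll\eta^{-q}$. There are $\OO(e^x)$ imprimitive classes in this range. So, writing $\ell_0(\gamma)$ for the length of the underlying prime geodesic, we need only bound
\[ \sum_{[\gamma]}\ell_0(\gamma)\Phi(\tr\gamma/N)F(\gamma)=\int_M\sum_{\gamma\in\Gamma}\Phi(\tr\gamma/N)\,\psi\big(\cosh2d(z,\operatorname{axis}\gamma)\big)F(\gamma)\,\dd z. \]
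Here $\psi\in C_c^\infty(\R)$ is fixed with $2\pi\int_0^\infty\psi(\cosh2r)\sinh r\cosh r\,\dd r=1$. The identity follows by unfolding each conjugacy class.

Let $z$ range over a bounded fundamental domain. By \eqref{axis}, with $z$ as base point, the inner sum has the shape \eqref{smooth-sum} with $\|w\|_{C^q}\ll\eta^{-q}$. To keep the denominator in \eqref{axis} away from zero, we include in $w(u)$ a smooth cutoff to $|\det u|\leqslant\frac1{100}$, which does not affect the points $u=\gamma/N$. Altogether,
\[ S(I,J;\xi)\ll\eta^{-q}e^{(2-\delta)x}+\eta e^{2x}+e^{5x/3}, \]
and we take $\eta=e^{-\delta x/(q+1)}$.
\end{proof}

We also need to pass from sets of matrices to sets of classes.

\begin{lemma}\label{classes}
Let $x=2\log Z$. If $\mu_Z(B)\geqslant Z^{-\oo(1)}$, then $B$ meets $e^{(2-\oo(1))x}$ primitive classes of $\Gamma$ of length at most $x$.
\end{lemma}

\begin{proof}
An element of $\Gamma_Z$ has length $\ell\leqslant x$. By \eqref{axis}, its axis is at a distance $r$ from $o$ with $e^{2r}\ll e^{x-\ell}$. Counting orbit points in a tube of radius $r$ about the axis shows that its class has $\OO(\ell e^{x-\ell})$ members in $\Gamma_Z$. For fixed $\epsilon>0$, the classes with $\ell\leqslant(1-\epsilon)x$ thus account for $\OO(xe^{(2-\epsilon)x})$ elements, a negligible part of $B$. So $B$ meets $e^{(2-\epsilon-\oo(1))x}$ classes, and only $\OO(e^x)$ of them are imprimitive.
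\end{proof}

\subsection{The sharp range}

The obstruction to cancellation comes from the following lemma. We use the notation of \S\ref{range-sec} for a number field $K$ that is dense in $\F\in\{\R,\CC\}$.

\begin{lemma}\label{minkowski}
Let $R_v\geqslant1$ be given for $v\neq v_0$, with $R_v=1$ outside a fixed finite set, and let $0<\tau<1$. There is $\xi\in\F$ with
\[ 1\leqslant|\xi|\ll\tau^{-[K:\Q]}\prod\nolimits_{v\neq v_0}R_v^{d_v} \]
such that $\re(\xi t)\in\Z+\OO(\tau)$ for every $t\in K$ satisfying $|t|_v\leqslant R_v$ at all $v\neq v_0$.
\end{lemma}

\begin{proof}
By Minkowski's theorem, there is $\zeta\in K^\times$ obeying the stated upper bound at $v_0$, with $|\zeta|_v\leqslant1/R_v$ at the finite places and $|\zeta|_v\leqslant\tau/R_v$ at the other archimedean places. The product formula gives $|\zeta|\geqslant1$. Since $\zeta t$ is an algebraic integer, its trace to $\Q$ is an integer, and this trace equals $[\F:\R]\re(\zeta t)+\OO(\tau)$. Take $\xi=[\F:\R]\zeta$.
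\end{proof}

\begin{proof}[Proof of Theorem~\ref{range}]
The contribution of $v_0$ to the height shows that $\kappa_j\geqslant1$. Lemma~\ref{classes} with $B=\Lambda_Z$, together with \eqref{liouville}, shows that $\kappa_j<\infty$.

We prove (b) first. Choose $j$ with $\kappa_j=\kappa$, fix $\epsilon>0$, and put $X=e^{m_jx/2}$. Along a sequence $x\to\infty$, a proportion $X^{-\oo(1)}$ of the prime geodesics of length at most $x$ have $t=\chi_j(\gamma)\in K_j$ and $H(t)\leqslant X^{\kappa+\epsilon}$. We may also assume that $|t|\geqslant X^{1-\epsilon}$. All these $t$ are integral outside a fixed finite set of places. By dyadic pigeonholing, there are $R_v$ with $\prod_{v\neq v_0}R_v^{d_v}\ll X^{\kappa-1+2\epsilon}$ such that $|t|_v\leqslant R_v$ at all $v\neq v_0$ for a proportion $\eta=X^{-\oo(1)}$ of the geodesics.

Apply Lemma~\ref{minkowski} with $\tau$ a small multiple of $\eta$, and call the resulting frequency $\xi_j$. The values $\re\xi_j\chi_j(\gamma)$ then have discrepancy $\gg\eta$ modulo one. By the Erd\H{o}s--Tur\'an inequality, for some $1\leqslant h\ll1/\eta$ the Weyl sum at $h\xi_j$, over all prime geodesics of length at most $x$, has size $e^{(2-\oo(1))x}$. Since $1\leqslant|h\xi_j|\leqslant X^{\kappa-1+3\epsilon}$, this proves (b).

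By (b) and Proposition~\ref{geodesic-sums}, we have $c^\ast\leqslant\kappa<\infty$. On the other hand, $H(\chi_j(\gamma))\ll H(\rho_j(\gamma))$ on $\Lambda$. So Proposition~\ref{heights} and Lemma~\ref{classes} give $\kappa_j\leqslant c^\ast$ for some $j\in\cJ$. Thus
\[ c^\ast=\kappa, \]
and (a) follows from Proposition~\ref{geodesic-sums}.

Finally, suppose that $\kappa_j=1$, and take $\cJ=\{j\}$, so that $c^\ast=1$. For every $\epsilon>0$, Proposition~\ref{heights} gives sets of $\mu_Z$-measure $Z^{-\oo(1)}$ on which $H(\rho_j(\gamma))\leqslant Z^{m_j(1+\epsilon)}$. Most of their elements have $\|\gamma\|\geqslant Z^{1-\epsilon}$, and hence $|\rho_j(\gamma)|_v\ll Z^{4m_j\epsilon}$ for all $v\neq v_0$. By Lemma~\ref{escape}(b), $\rho_j(\Lambda)$ is bounded at every $v\neq v_0$. By Lemma~\ref{algebra}(c), $\Gamma$ is arithmetic. This completes (c).
\end{proof}

\subsection{Equidistribution and arithmeticity}

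\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{stability}]
We have $\chi_{(a,b)}(\gamma)=U_a(\tr\gamma)U_b(\overline{\tr\gamma})$, where $U_a$ is a monic real polynomial of degree $a$. So, up to an additive constant,
\[ P(\tr\gamma)=\sum\nolimits_{m_j\leqslant\deg P}\re\xi_j\chi_j(\gamma)\qquad\text{with }\xi\neq0. \]
If $\Gamma$ is not arithmetic, then $\kappa>1$. Theorem~\ref{range}(a) therefore applies to $h\xi$ for all integers $1\leqslant h\leqslant e^{\delta'x}$, with $\delta'$ small and $x$ large. The Erd\H{o}s--Tur\'an inequality gives \eqref{main-eq}.

By \eqref{examples}, $e^{\ell}=\chi_{(1,1)}-2\cos\hol-e^{-\ell}$. In the sum of $e(h\alpha e^{\ell(\gamma)})$, the last term can be dropped at the cost of $\OO(he^x)$. Since Theorem~\ref{range}(a) is uniform in $J$, the middle term can be removed by partial summation in the holonomy, at the cost of a factor $\OO(h)$. We conclude as before.

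Now assume the hypothesis of Corollary~\ref{stability}. After adjoining $-1$ to $\Gamma'$, we have $\tr\gamma=\tr\gamma'+\oo(1)$ with $\gamma'\in\Gamma'$, along a set of classes of positive upper density. The subgroup $\Gamma'^{(2)}$ generated by squares has finite index. So we may assume that all these $\gamma'$ lie in one coset $\gamma_1\Gamma'^{(2)}$, with $\tr\gamma_1\neq0$. Then
\[ t=\tr\gamma_1\tr\gamma'=\tr(\gamma_1\gamma')+\tr(\gamma_1^{-1}\gamma') \]
is a sum of two traces of $\Gamma'^{(2)}$. Since $\Gamma'$ is arithmetic, $t$ is an integer of its invariant trace field, with $|t|_v\leqslant4$ at every archimedean $v\neq v_0$ \cite[Theorem 8.3.2]{MR}. Apply Lemma~\ref{minkowski} with $\tau$ much smaller than the density. It gives $\xi\neq0$ for which $\re(\xi\tr\gamma_1\tr\gamma)$ is not equidistributed modulo one. By the first part of the proof, $\Gamma$ is arithmetic, which proves the corollary. The same construction with $\Gamma'=\Gamma$ proves the converse in Theorem~\ref{main}.
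\end{proof}

\begin{remark}
The estimate \eqref{smooth-sum} is not restricted to class functions. Every real polynomial function on $G$ is a constant plus $\langle g,\rho(\cdot)\rangle$, for suitable $\cJ$ and $g$. So if $\Gamma$ is not arithmetic, then every non-constant real polynomial function on $G$ is equidistributed modulo one on the balls $\Gamma_N$.
\end{remark}

\end{document}
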